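# Finite-time blow-up of smooth solutions of the Kirchhoff equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kirchhoff equation $u_{tt}=(1+\int|\nabla u|^2)\Delta u$ has smooth solutions that blow up in finite time. This holds on an interval, on any domain, on tori and on $\mathbb R^d$. On $\mathbb R^d$ the data can be arbitrarily small in any Sobolev norm. More generally, among all smooth positive tension laws, only Pohozaev's laws $(c_1+c_2s)^{-2}$ give global smooth solutions for all smooth data.

## 1. Introduction

Let $A\ge0$ be a self-adjoint operator on a real Hilbert space, and let $m\in C^\infty([0,\infty))$ be positive. The Kirchhoff equation is
$$u_{tt}+m(|A^{1/2}u|^2)\,Au=0. \tag{K}$$
The classical case is $A=-\Delta$, $m(s)=1+s$. Put $\mathcal H^k=D(A^{k/2})\times D(A^{(k-1)/2})$. Data in $\mathcal H^k$, $k\ge3/2$, have a unique local solution [1, 2]. Whether smooth solutions are global has been the main question about (K) since Bernstein's paper of 1940 [6].

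### Previous results

Global existence is known in the following cases.

- The data are analytic (Bernstein [6], Pohozaev [21]), quasi-analytic (Nishihara [20]), or have suitable spectral gaps (Manfrin [15]).
- The domain is $\mathbb R^d$ and the data are small in a norm that gives decay (Greenberg–Hu [13], D'Ancona–Spagnolo [9]). Matsuyama and Ruzhansky developed asymptotic integration [17] with such applications in view, and treated systems in [18]. Whether smallness in an unweighted Sobolev norm suffices is recorded as open in [4].
- The law is $m(s)=(c_1+c_2s)^{-2}$. Then (K) is globally well-posed in $\mathcal H^k$ for all $k\ge3/2$ (Pohozaev [22]; Campos–Killip–Vişan [7, Theorem 1.3]).

The best negative result for smooth $m$ is due to Ghisi and Gobbino [11, 12]. They obtain finite-time blow-up for an abstract equation **with an external force**, using a specially constructed non-monotone $m$. To our knowledge, blow-up without forcing was not known for any smooth positive $m$.

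### Results

We assume that for some $\delta_0>0$,
$$\operatorname{dist}(\lambda,\operatorname{spec}A^{1/2})\le\lambda^{1-\delta_0}\quad\text{for all large }\lambda. \tag{S}$$
This holds on flat tori and for every nonnegative self-adjoint realization of $-\Delta$ on an open subset of $\mathbb R^d$. To see this, test $A-\lambda^2$ on $\chi(x)\cos\lambda x_1$ with $\chi\in C_c^\infty$.

**Theorem 1.** *Assume (S), and suppose that $m^{-1/2}$ is not an affine function. For every $\alpha\in(0,\frac12]$ there are $\beta_0>0$, $T_*<\infty$ and a solution of (K) on $[0,T_*)$ such that*
$$u,\ u_t\in C\big([0,T_*);D(e^{A^{\beta_0}})\big),\qquad \limsup_{t\uparrow T_*}\|(u,u_t)(t)\|_{\mathcal H^{1+\alpha}}=\infty .$$

In particular, the string equation $u_{tt}=(1+\int_0^\pi u_x^2\,dx)u_{xx}$ with fixed ends has Gevrey data whose solution blows up. Combining Theorem 1 with [22, 7] gives a classification.

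**Corollary 2.** *Assume (S). All data in $\bigcap_k\mathcal H^k$ have global solutions in that class if and only if $m(s)=(c_1+c_2s)^{-2}$ with $c_1>0$ and $c_2\ge0$.*

**Theorem 3.** *Let $d\ge1$ and $k\ge2$. The classical Kirchhoff equation on $\mathbb R^d$ has data in $H^\infty\times H^\infty$, arbitrarily small in $H^k\times H^{k-1}$, whose solution blows up in $H^{3/2}\times H^{1/2}$ in finite time.*

We do not treat Gevrey orders close to $1$, or small smooth data on bounded domains.

These theorems contradict the global existence claims in the preprints [16, 19]. The argument of [16] rests on its Theorem 2.3, a bound for $v_{tt}=c(t)\Delta v$ that is uniform in time and depends only on $\inf c$ and $\sup c$. That bound fails for periodic $c$, by parametric resonance. Recent work treats the problem as open [14].

### The mechanism

The solution is built in stages. At stage $n$, a *carrier* mode of frequency about $N^n$ has energy about $N^{-\delta n}$. A nearby mode, the *trigger*, is unstable and makes homoclinic excursions. Each excursion moves a little energy between *rungs* of frequencies about $rN^n$, $2\le r\le N$. The direction of transfer depends on the phases at the time of the excursion.

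The carriers left from earlier stages modulate the tension and split the homoclinic loop. This leaves many possible excursion times, and we choose those that move energy up the ladder. The top rung becomes the next carrier. The durations of the stages are summable.

Several ideas come from earlier work. The variables of §2 are the diagonal variables of asymptotic integration [17]. The instability of a single mode is studied in [8], and the three-frequency resonances in [5]. The almost conserved quantities of §4 are analogues of the integrals of Pohozaev's equation [7]. Gaining energy through a choice of homoclinic excursions is the idea of Arnold diffusion [3]; see also [10].

## 2. Reduction to a system of oscillators

Put
$$g=\tfrac12m^{-1/2},\qquad \kappa=-\tfrac12g_s,\qquad \kappa_1=\tfrac12gg_{ss}.$$
Since $g$ is not affine, there is $s_*\ge0$ with $\kappa(s_*)\kappa_1(s_*)\ne0$. For $m=1+s$ we take $s_*=0$. Multiplying $u$ by a constant, we may assume $\kappa(s_*)=\varsigma\in\{1,-1\}$. We use $m$ only near $s_*$, extending it smoothly if $s_*=0$.

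Let $s=|A^{1/2}u|^2$, and introduce a new time $t$ by $dt_{\rm phys}=g(s)\,dt$. Let $u_j$ be the component of $u$ along an eigenvector of $A^{1/2}$ with eigenvalue $\lambda_j>0$. Then $q_j=\lambda_ju_j$ and $p_j=du_j/dt_{\rm phys}$ satisfy
$$q_j'=\lambda_jg\,p_j,\qquad p_j'=-\lambda_jq_j/(4g). \tag{2.1}$$
Set $z_j=m^{1/4}q_j-im^{-1/4}p_j$ and $B_j=z_j^2=a_je^{i\theta_j}$. We obtain
$$z_j'=\tfrac i2\lambda_jz_j-\kappa Y\bar z_j,\qquad s'=-gY,\qquad Y=\sum_j\lambda_j\operatorname{Im}B_j. \tag{2.2}$$
Consequently
$$\begin{gathered}B_j'=i\lambda_jB_j-2\kappa Ya_j,\qquad \kappa'=\kappa_1Y,\\ (\log a_j)'=-2\kappa Y\cos\theta_j,\qquad \theta_j'=\lambda_j+2\kappa Y\sin\theta_j .\end{gathered} \tag{2.3}$$
Conversely, (2.2) implies (2.1) and the constancy of $s-\sum q_j^2$. We always prescribe $(q_j,p_j)(0)$ and put $s(0)=\sum q_j(0)^2$.

Let $\mathcal N=\sum\lambda_ja_j$. Take as unknowns $s$ and the increments of $\log z_j-i\lambda_jt/2$ for the nonzero modes. In the supremum norm, the vector field and its first two derivatives are bounded by $C\mathcal N$. So solutions depend smoothly on their data, and they continue while $\mathcal N$ is bounded and $s$ stays near $s_*$.

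**Continuous spectrum.** The system (2.2) makes sense for any frequencies $\lambda_j\in\operatorname{spec}A^{1/2}$. To *thicken* mode $j$, choose a unit vector $f_j$ whose spectral measure is supported in a small interval around $\lambda_j$. Replace the $j$-th equation by the same equations for all $\lambda$ in that interval, with a common initial value. In sums over modes, integrate the $j$-th term against the spectral measure. Estimates on a thick mode are understood uniformly in $\lambda$.

By Gronwall's lemma, thickening finitely many modes with small enough intervals changes a solution arbitrarily little on a given compact time interval. If all modes are thick, with disjoint intervals, then
$$u=\sum_jA^{-1/2}q_j(t,A^{1/2})f_j \tag{2.4}$$
solves (K). When $A$ has discrete spectrum, thickening can be ignored.

## 3. The modes and the induction

Fix $\delta<\min(\delta_0,\alpha,1/100)$ with $1/\delta\in\mathbb N$. We then choose a large integer $N$, a large number $R$, and a large integer $n_0$, in this order.

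Constants $C$ do not depend on $N$ or $R$. Constants in $O_N(\cdot)$ may depend on $N$. Positive constants $c$, and those in $O(\cdot)$ and $\asymp$, may depend on both. No constant depends on $n$ or $n_0$. The symbol $o(1)$ refers to $n_0\to\infty$, uniformly in $n\ge n_0$.

Define
$$\epsilon_n=N^{-\delta n},\qquad \gamma_n=N^n\epsilon_n,\qquad W_n=\gamma_n^{-1}\epsilon_n^{-5/4},\qquad \ell_n=\epsilon_n^{-1/8},$$
$$t_{n_0}=0,\qquad t_{n+1}=t_n+(1+\epsilon_n^{1/10})W_n .$$
Since $W_{n+1}\le N^{-1/2}W_n$, the limit $t_\infty=\lim t_n$ is finite.

Generation $n$ consists of a carrier $(n,1)$, rungs $(n,r)$ for $2\le r\le N$, and a trigger $(n,*)$. We identify $(n,N)$ with $(n+1,1)$. Put $d_{n,1}=0$. For $r\ge2$ put $d_{n,r}=R^r$ if $n$ is even, and $d_{n,r}=R^{N+r}$ if $n$ is odd. Choose frequencies in $\operatorname{spec}A^{1/2}$ with
$$\begin{gathered}\lambda_{n,1}=N^n+O(\gamma_n),\qquad \lambda_{n,r}=r\lambda_{n,1}+(d_{n,r}+o(1))\gamma_n,\\ \lambda_{n,*}=\lambda_{n,1}+(\varsigma+o(1))\gamma_n .\end{gathered} \tag{3.1}$$
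This is possible. The relations without the $o(1)$ terms are solved by $\lambda_{n,1}=N^n(1-N^{-1}\sum_{k\ge n}d_{k,N}\epsilon_k)$, and by (S) each resulting frequency is within $o(\gamma_n)$ of the spectrum.

The *nominal frequency* of $(n,r)$ is $rN^n$, and that of $(n,*)$ is $N^n$.

We use the following modes and initial values.

- If $s_*>0$, there is one background mode of fixed frequency, with $(q,p)=(\sqrt{s_*},0)$.
- The carriers with $n_0/2\le k\le n_0$ start at $z_{k,1}=i\sqrt{\epsilon_k}$.
- The rungs with $k\ge n_0$ start at $z_{k,r}=ie^{-\ell_k/2}$.
- The triggers with $k\ge n_0$ start at zero for now.

Stage $n$ changes the initial value $(q,p)$ of the trigger $(n,*)$, and of no other mode.

A mode is *frozen* at stage $n$ if it is the background mode or has nominal frequency below $N^n\epsilon_n^4$. Put $\omega_n=\sum_{n_0\le k<n}\epsilon_k^{1/5}$, which is $o(1)$.

**Statement $(P_n)$.** There is a solution on $[0,t_n+W_n]$ in which the triggers of generations $k\ge n$ vanish, the thick modes are exactly the frozen ones, and the following hold.

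**(a)** We have $|s-s_*|\le\omega_n$ on $[0,t_n]$, and $\int_0^{t_n}\mathcal N\,dt\le4\gamma_{n-1}W_{n-1}$.

**(b)** At time $t_n$ we have $|\log(a_{n,1}/\epsilon_n)|\le\frac1{100}$, and
$$\begin{aligned}|\log(a_{k,1}/\epsilon_k)|&\le\tfrac1{50}+\omega_n &&(k<n),\\ \log a_{k,r}&\le9\log\epsilon_k+\omega_n&&(k<n,\ 1<r<N),\\ |\log a_{k,r}+\ell_k|&\le\omega_n&&(k\ge n,\ r>1).\end{aligned}$$

**(c)** The earlier triggers satisfy
$$\begin{aligned}a_{n-1,*}(t)&\le\epsilon_n^9e^{-\gamma_{n-1}(t-t_n)/6}&&(t_n\le t\le t_n+W_n),\\ \log a_{k,*}(t_n)&\le-\tfrac1{10}(1+2^{k+1-n})\gamma_kW_{k+1}&&(k\le n-2).\end{aligned}$$

Conditions on absent modes are void. For $n=n_0$ the initial values satisfy (a)–(c), and existence on $[0,W_{n_0}]$ is supplied by Step 2 of §7. Sections 4–7 prove that $(P_n)$ implies $(P_{n+1})$.

## 4. Averaging and the exchange of energy

Fix $n$ and put
$$\gamma=|\lambda_{n,*}-\lambda_{n,1}|,\qquad \epsilon=\gamma N^{-n},\qquad \bar\epsilon=\epsilon^{0.96},\qquad \tau=\gamma(t-t_n),\qquad \nu_j=\lambda_j/\gamma .$$
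Thus $\gamma/\gamma_n=\epsilon/\epsilon_n=1+o(1)$. We also divide $Y$ by $\gamma$. Then (2.2) and (2.3) hold with $\nu_j$ in place of $\lambda_j$ and with $\tau$-derivatives, which we write as dots.

Let $J$ be the $\tau$-interval corresponding to $[t_n,t_{n+1}+W_{n+1}]$. Its length is at most $2\epsilon^{-5/4}$.

The modes of generation $n$ are called *active*, and are written $1,\dots,N,*$. All other modes are *passive*. The *visible* modes are the active ones and the non-frozen carriers $(k,1)$ with $k<n$.

In §§4–6 we work on a part of $J$ that starts at $0$ and on which
$$\begin{gathered}|s-s_*|\le\omega_n+\epsilon^{1/2},\qquad \frac{a_1+a_*}{\epsilon}\in[0.95,1.05],\qquad \frac{a_{k,1}}{\epsilon_k}\in[0.95,1.05]\quad(k<n),\\ a_*\le0.7\epsilon,\qquad \sum_{r=2}^Na_r\le2\epsilon_{n+1},\qquad \sum_{\rm invisible}\nu_ja_j\le\epsilon^3 .\end{gathered} \tag{B}$$
These bootstrap assumptions are recovered in §7. They imply
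$$\sum_j\nu_ja_j=O(1),\qquad \sum_{\rm passive}\nu_ja_j\le CN^{\delta-1},\qquad S:=\sum_{\rm visible}a_j=O(\bar\epsilon). \tag{4.1}$$

### First-order averaging

Introduce signed modes by $\nu_{-l}=-\nu_l$ and $B_{-l}=\bar B_l$. Then $Y=\frac1{2i}\sum_{\pm}\nu_lB_l$. Given a mode $j$ and a set $\mathcal S$ of signed modes, put
$$Z_j=z_j+\chi_j\bar z_j,\qquad \chi_j=-\frac\kappa2\sum_{l\in\mathcal S}\frac{\nu_lB_l}{\nu_l-\nu_j},\qquad \varrho_j=\sum_{l\in\mathcal S}\frac{|\nu_l|a_l}{|\nu_l-\nu_j|}.$$
Direct differentiation gives
$$\dot Z_j=\tfrac i2\nu_jZ_j+(\dot\chi_j-i\nu_j\chi_j-\kappa Y)\bar z_j-\kappa Y\chi_jz_j .$$
By (2.3), when $\varrho_j$ is small this becomes
$$\dot Z_j=\tfrac i2\nu_jZ_j+\tfrac i2\kappa\sum_{l\notin\mathcal S}\nu_lB_l\,\bar Z_j+O(\varrho_j)Z_j . \tag{4.2}$$
Here and below, a term such as $O(\varrho_j)Z_j$ denotes a real-linear map of that size applied to $Z_j$.

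Modes with different nominal frequencies satisfy $|\nu_l-\nu_j|\ge\max(|\nu_l|,\nu_j)/(2N)$. We use two choices of $\mathcal S$.

**(I)** For non-frozen $j$, take all signed visible modes whose nominal frequency differs from that of $j$. Then $\varrho_j=O(\bar\epsilon)$, and $\varrho_j=O(\epsilon)$ if $j$ is active.

**(II)** For passive $j$, take all signed active modes. Then $\varrho_j=O(\epsilon)$.

In this section we use (I). If $j$ is neither a trigger nor mode $1$, then
$$\frac d{d\tau}\log Z_j^2=i\nu_j(1+\kappa|Z_j|^2)+O(\bar\epsilon), \tag{4.3}$$
and the error is $O(\epsilon)$ if $j$ is active. With $P=Z_1^2+Z_*^2$ we have
$$\dot Z_j=\tfrac i2\nu_jZ_j+\frac{i\kappa}{2\epsilon}P\bar Z_j+O(\epsilon)Z_j\qquad(j=1,*). \tag{4.4}$$
In particular $E=|Z_1|^2+|Z_*|^2$ satisfies $\dot E=O(\epsilon)E$. For an earlier non-frozen trigger,
$$\Big|\frac d{d\tau}\log|Z_{k,*}|\Big|\le C\gamma_k/\gamma+O(\bar\epsilon). \tag{4.5}$$

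From now on we write the formulas for $\varsigma=1$, so that $\nu_*=\nu_1+1$. If $\varsigma=-1$, the principal part of (4.4), written for $e^{-i\nu_1\tau/2}Z_j$, is the complex conjugate of the one we treat. One then replaces $\zeta,\mu$ in §5 by $\bar\zeta,-\mu$. This changes only the signs of some real coefficients, and those signs play no role.

### The ladder

Let $\flat=(n-1,N-1)$. Define the phases of the *links* $0,1,\dots,N-1$ by
$$\varphi_0=\theta_*-\theta_{n-1,1}-\theta_\flat,\qquad \varphi_1=2\theta_*-\theta_2,\qquad \varphi_r=\theta_*+\theta_r-\theta_{r+1}\quad(2\le r<N).$$
Link $0$ is absent if $n=n_0$.

Let $\kappa^0$ be the value of $\kappa$ at $\tau=0$. Put $\Omega_*=\nu_1+\kappa^0E/\epsilon$, and $\Omega_j=\nu_j(1+\kappa^0|Z_j|^2)$ for the modes in (4.3). Let $\Delta_r$ be obtained from $\varphi_r$ by replacing each $\theta$ with $\Omega$. By (3.1),
$$\begin{aligned}\Delta_r&=d_{n,r}-d_{n,r+1}+O_N(1)\qquad(r\ge1),\\ \Delta_0&=N^{\delta-1}(d_{n-1,N}-d_{n-1,N-1})+O_N(1).\end{aligned} \tag{4.6}$$
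The leading powers of $R$ in these $N$ numbers are all different. Define
$$F_r=-\frac{\kappa_1a_*}{2\Delta_r}\sin\varphi_r\quad(r\ne1),\qquad F_1=-\frac{\kappa_1a_*}{2\Delta_1}\operatorname{Im}\big(\epsilon^{-1}Pe^{-i\theta_*}e^{i\varphi_1}\big).$$

Write $f\equiv\tilde f$ if the integral of $f-\tilde f$ over every subinterval is $O(\epsilon^{1/4})$. Terms of size $O(\epsilon^{3/2})$ are $\equiv0$. So are derivatives of functions of size $O(\epsilon^{1/4})$.

**Lemma 4.1.** *Assume (B).*

*(i) The variable $s$ changes by $O(\bar\epsilon)$, and $\sum_{\rm active}a_j$ changes by $o(\epsilon)$.*

*(ii) The quantity $\log a_j$ changes by $O(\epsilon^{1/4})$, uniformly in $j$, for all frozen modes and for all passive modes other than $\flat$ and the triggers.*

*(iii) Put $y_r=a_r/\epsilon$ for $2\le r\le N$, and set $y_1=1$ and $y_{N+1}F_N=0$. Then*
$$\frac d{d\tau}\log y_r\equiv r\,(y_{r-1}F_{r-1}-y_{r+1}F_r)\quad(2\le r\le N),\qquad \frac d{d\tau}\log a_\flat\equiv\nu_\flat a_{n-1,1}F_0 . \tag{4.7}$$

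*Proof.* **Step 1: the variables $s$ and $S$, and the frozen modes.** Let $D=\sum_{\rm visible}\operatorname{Re}B_j$. By (2.3),
$$\dot D=-(1+2\kappa S)Y+O(\epsilon^3),\qquad \dot S=-2\kappa DY,\qquad \dot s=-gY .$$
Let $(\mathsf D,\mathsf S)(s)$ solve the linear system $g\mathsf D_s=1+2\kappa\mathsf S$, $g\mathsf S_s=2\kappa\mathsf D$, with the same values at $\tau=0$. Variation of constants gives
$$(D,S)=(\mathsf D,\mathsf S)(s)+O(\epsilon^{7/4}).$$
Since $\mathsf D_s\asymp1$ and $D=O(\bar\epsilon)$, the variable $s$ changes by $O(\bar\epsilon)$. Hence $S$ changes by $O(\bar\epsilon^2+\epsilon^{7/4})=o(\epsilon)$.

For a frozen mode $\nu_j|J|=O(\epsilon^{7/4})$, so (ii) follows from (2.1).

**Step 2: a second-order identity.** Let $j$ be non-frozen, and neither a trigger nor mode $1$. Equations (2.3) give the exact identity
$$\frac d{d\tau}\big[a_ja_l(1-\cos(\theta_l-\theta_j))\big]=(\nu_l-\nu_j)a_ja_l\sin(\theta_l-\theta_j).$$
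Summing over signed visible modes $l\ne j$, define
$$\Phi=\sum_l\frac{\nu_l}{\nu_l-\nu_j}a_l\big(1-\cos(\theta_l-\theta_j)\big)=O(\bar\epsilon).$$
Then $\frac d{d\tau}(a_j\Phi)=2a_j(Y+O(\epsilon^3))\cos\theta_j$. It follows that
$$\frac d{d\tau}\log\big(a_j(1+\kappa\Phi)\big)=\kappa_1Y\Phi+O(\bar\epsilon^2).$$
Using $Y=-\dot D+O(\bar\epsilon)$, $\dot\Phi=2Y\cos\theta_j+O(\bar\epsilon)$ and $\dot\theta_j=\nu_j+O(1)$, we find
$$Y\Phi=-\frac d{d\tau}(D\Phi+D^2\cos\theta_j)-\nu_jD^2\sin\theta_j+O(\bar\epsilon^2).$$
Since $\dot\kappa_1=O(1)$, we conclude that
$$\frac d{d\tau}\log a_j\equiv-\kappa_1\nu_jD^2\sin\theta_j=\frac{\kappa_1\nu_j}4\sum_{l,l'}\operatorname{Im}\big(B_lB_{l'}e^{-i\theta_j}\big), \tag{4.8}$$
where $l,l'$ run over the signed visible modes.

**Step 3: nonresonant terms.** If $\nu_j\le\epsilon^{-1/3}$, the right side of (4.8) is $O(\epsilon^{3/2})$. So assume $\nu_j>\epsilon^{-1/3}$. The three frequencies in each term then differ from their nominal values by $o(\nu_j)$.

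If $j$ is visible, the sum of the terms with $l=j$ vanishes, by the symmetry $l'\to-l'$. The same holds for $l'=j$. Removing both sums leaves a multiple of the term $l=l'=j$, which has frequency $\nu_j$.

Now let $l,l'\ne j$, and let $j$ have nominal frequency $rN^k$ with $1\le r<N$. The nominal value of $\lambda_l+\lambda_{l'}-\lambda_j$ is either zero or at least $N^{k-2}$ in modulus. Indeed, it is a multiple of $N^{k-2}$ unless one of $l,l'$ has nominal modulus below $N^{k-2}$. In that case the other differs nominally from $j$ by at least $N^{k-1}$.

Thus all nominally nonzero terms have $|\nu_l+\nu_{l'}-\nu_j|\ge c\nu_j$. Integrate them by parts. The boundary terms and the new integrands each add up to $O(\bar\epsilon^2)$, so these terms are $\equiv0$.

**Step 4: resonant terms without the modes $1,*$.** In a nominally zero term, the three nominal moduli are $rN^k$, $r'N^k$ and $(r+r')N^k$, with $r+r'\le N$ and $k\le n+1$. This follows from their base-$N$ expansions. Here $\nu_j=O(1/\epsilon)$. We may therefore freeze $\kappa_1$ and replace each $z$ by $Z$, at a cost $O(\bar\epsilon^3/\epsilon)\equiv0$.

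Suppose neither $l$ nor $l'$ is $\pm1$ or $\pm*$. By (4.3), $\Psi=B_lB_{l'}e^{-i\theta_j}$ satisfies
$$\dot\Psi=i\Delta\Psi+O(\bar\epsilon^3),\qquad \Delta=\Omega_l+\Omega_{l'}-\Omega_j .$$
For large $R$,
$$|\Delta|=\big(d_{k,r+r'}-d_{k,r}-d_{k,r'}+O_N(1)\big)\gamma_k/\gamma\ge\gamma_k/\gamma .$$
Hence $\nu_j/\Delta=O(1/\epsilon)$ and $\dot\Delta=O(\bar\epsilon\Delta)$. Therefore
$$\nu_j\Psi=\frac d{d\tau}\frac{\nu_j\Psi}{i\Delta}+O(\bar\epsilon^3/\epsilon)\equiv0 .$$

**Step 5: the links.** The remaining terms involve the nominal frequency $N^n$, and so $k=n$ or $k=n-1$. If $k=n-1$, the other visible mode must be $(n-1,1)$, and then $j=\flat$. The remaining part of the sum in (4.8) is thus the imaginary part of the following expressions:

- $2PB_{r-1}e^{-i\theta_r}+2\bar PB_{r+1}e^{-i\theta_r}$ for $j=r$. The first term is replaced by $P^2e^{-i\theta_2}$ if $r=2$, and the second is absent if $r=N$.
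- $2P\bar B_{n-1,1}e^{-i\theta_\flat}$ for $j=\flat$.

By (4.4), $\dot P=i\Omega_*P+iZ_*^2+O(\epsilon\bar\epsilon)$. So, in the $Z$ variables, $\Psi=Pe^{i(\theta_r-\theta_{r+1})}$ satisfies
$$\dot\Psi=i\Delta_r\Psi+ia_*e^{i\varphi_r}+O(\epsilon\bar\epsilon).$$
The coefficients of $\Psi$ in (4.8), and $1/\Delta_r$, are $O(1)$ with derivatives $O(\bar\epsilon)$. Integration by parts therefore replaces $\Psi$ by $-a_*e^{i\varphi_r}/\Delta_r$. Link $0$ is identical. For link $1$ it replaces $P^2e^{-i\theta_2}$ by $-2PB_*e^{-i\theta_2}/\Delta_1$. This proves (ii) and (iii).

Finally, by (ii) the visible passive energies change by $O(\bar\epsilon\epsilon^{1/4})=o(\epsilon)$ in total. Subtracting them from $S$ completes the proof of (i). ∎

## 5. The saddle

Put $\tilde s=s-g(s)\sum_{\rm active}\operatorname{Re}B_j$, and define
$$\zeta=\frac{Z_*\bar Z_1}{|Z_1|\sqrt E}=\sqrt x\,e^{i\phi/2},\qquad \vartheta=\arg Z_1^2,\qquad \mu=\frac{\kappa(\tilde s)E}{\epsilon}\in[0.9,1.1].$$
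Collect all remaining variables in a vector $\mathfrak c$. Its entries are:

- $\tilde s$ and $\log E$;
- $\log|Z_r|$ and $N^{-2}\arg Z_r$, for $2\le r\le N$;
- $\log Z_j$ for all passive $j$, now defined with choice (II).

We measure variations of $\mathfrak c$ in the supremum norm. By (4.2)–(4.4),
$$\begin{aligned}\dot\zeta&=\mathcal V_\mu(\zeta)+O(\epsilon)\zeta,\\ \dot\vartheta&=\nu_1+\mu-2\mu(\operatorname{Im}\zeta)^2+O(\epsilon),\\ \dot{\mathfrak c}&=G(\mathfrak c)+O(\epsilon),\qquad\qquad \|DG\|\le\tfrac1{10}.\end{aligned} \tag{5.1}$$
Here $\mathcal V_\mu$ is the smooth vector field given in polar form by
$$\dot x=\mu x(1-x)\sin\phi,\qquad \dot\phi=1-\mu(1-2x)(1-\cos\phi). \tag{5.2}$$

To check the bound on $DG$, let $Y_{\rm p}$ be the passive part of $Y$. Up to $O(\epsilon)$, the derivative of $\tilde s$ is $-gY_{\rm p}$, and that of a passive $\log Z_j$ is $\frac i2\nu_j-\kappa Y_{\rm p}\bar Z_j/Z_j$. By (4.1), these have Lipschitz constant at most $CN^{\delta-1}$. The weighted rung phases contribute at most $C/N$, and the other entries of $G$ vanish.

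The $O(\epsilon)$ coefficients in (5.1) also have first derivatives of size $O(\epsilon)$ with respect to $(\zeta,\vartheta,\mathfrak c)$. Indeed, differentiation with respect to $s$, $z_*/\sqrt\epsilon$ and the other $\log z_j$ preserves the bound on every sum used in deriving (4.2). In these variables, the passage from $(z,s)$ to $(Z,\tilde s)$ is $O(\epsilon)$-close to the identity in $C^1$.

### The homoclinic orbit

For constant $\mu$, system (5.2) conserves
$$h_\mu=x\big(1-\mu(1-x)(1-\cos\phi)\big).$$
Near $\zeta=0$ we have $h_\mu=\xi_+\xi_-$, in the smooth coordinates
$$\xi_\pm=\operatorname{Re}\zeta\pm\sqrt{2\mu(1-|\zeta|^2)-1}\;\operatorname{Im}\zeta .$$
In these coordinates (5.2) reads
$$\dot\xi_\pm=\pm\big(\beta+O(|\xi|^2)\big)\xi_\pm,\qquad \beta=\tfrac12\sqrt{2\mu-1}>0.44 .$$

On $\{h_\mu=0\}$ we have $\dot x^2=x^2(2\mu-1-2\mu x)$. So the branch $\xi_+>0$, $\xi_-=0$ is a homoclinic orbit $\zeta^0(\tau)$, with
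$$|\zeta^0|^2=X(\tau)=\Big(1-\frac1{2\mu}\Big)\operatorname{sech}^2\beta\tau,\qquad \hat X(\nu)=\int Xe^{i\nu\tau}d\tau=\frac{\pi\nu X(0)}{\beta^2\sinh(\pi\nu/2\beta)}>0 .$$
Along this orbit, ignoring the $O(\epsilon)$ terms, we have
$$\dot\theta_*=\dot\vartheta+\dot\phi=\nu_1+\mu,\qquad \frac{xPe^{-i\theta_*}}E=\Big(1-\frac1\mu\Big)X-\frac i\mu\dot X. \tag{5.3}$$

### The modulation of $\mu$

Set
$$\eta=\epsilon^{1-\delta},\qquad T=\log^2(1/\epsilon),\qquad \rho=T^{-2}.$$
The earlier carriers satisfy $a_{k,1}\asymp\eta\,\nu_{k,1}^{-\delta}$. Since $\eta\gg\epsilon$, those with $\nu_{k,1}\asymp1$ dominate the errors in (5.1).

**Lemma 5.1.** *For $0\le\tau-\tau_0\le2T$,*
$$\mu(\tau)=\mu(\tau_0)+b(\tau)+O(\eta\epsilon^{\delta/5}),$$
*where $b(\tau_0)=0$ and*
$$\dot b(\tau)=\frac{\mu\kappa_1}\kappa\sum_k\nu_{k,1}a_{k,1}\sin\big(\theta_{k,1}+\nu_{k,1}(\tau-\tau_0)\big).$$
*The sum is over visible carriers with $\nu_{k,1}\le\epsilon^{-1/4}$, and all coefficients and phases are evaluated at $\tau_0$. For all real $\tau$, we have $b(\tau)=O(\eta(1+|\tau-\tau_0|))$.*

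*Proof.* The other visible modes have total energy $O(\eta\epsilon^{\delta/4})$. Since $\nu_j\operatorname{Im}B_j=-\operatorname{Re}\dot B_j+O(a_j)$, they contribute $O(\eta\epsilon^{\delta/4}T)$ to $\int_{\tau_0}^\tau Y$. The invisible modes contribute $O(\epsilon^3T)$.

For the carriers in the sum, (4.3) gives
$$B_{k,1}(\tau)=B_{k,1}(\tau_0)e^{i\nu_{k,1}(\tau-\tau_0)}\big(1+O(\epsilon^{-1/4}\bar\epsilon T)\big).$$
Now $\kappa$ changes by $\kappa_1(\tau_0)\int Y+O((\int Y)^2)$, while $\log E$ changes by $O(\epsilon T)$ and $\tilde s-s=O(\epsilon)$. This proves the expansion. The bound on $b$ follows by summing $\eta\nu_{k,1}^{-\delta}\min(2,\nu_{k,1}|\tau-\tau_0|)$ over $k$. ∎

### Families of solutions

A *family* is a $C^1$ curve of solutions obtained by varying the initial value of the trigger $(n,*)$. Derivatives along a family are always taken at fixed time.

A family is *standard of size $w\le\rho$ at time $\tau_0$* if it can be parametrized by $U\in[-\frac12,\frac12]$ so that, at $\tau_0$,
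$$\xi_+=wU,\qquad |\xi_-|+|\partial_U\xi_-|\le\frac{\eta w}\rho,\qquad |\partial_U\vartheta|\le\rho,\qquad \|\partial_U\mathfrak c\|\le\frac\epsilon{\rho^2}. \tag{5.4}$$
Here $\xi_\pm$ are computed with a constant $\mu_0$, equal to $\mu(\tau_0)$ on one member of the family.

The next lemma is a form of the inclination lemma.

**Lemma 5.2.** *Let $T/2\le\tau_2-\tau_1\le T$. Let $w_+\le w_-=O(\rho)$ be positive Lipschitz functions on $[\tau_1,\tau_2]$ with*
$$|\dot w_\pm|\le w_\pm/10,\qquad w_-/w_+=O(\rho^2/\eta).$$
*Assume that $w_+\le\rho$ and $w_-=O(w_+)$ at $\tau_2$.*

*Consider a family with $\mu(\tau_1)=\mu_0+O(\eta T)$ for a constant $\mu_0$. Compute $\xi_\pm$ with $\mu_0$, and put $U=\xi_+/w_+$, $V=\xi_-/w_-$. Suppose that at $\tau_1$ the family is a graph over $|U|\le\frac12$, with*
$$|V|,\quad|\partial_UV|,\quad\rho|\partial_U\vartheta|,\quad\eta^{-1}\|\partial_U\mathfrak c\|\ \le1 . \tag{5.5}$$
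*Then it has a subfamily that is standard of size $w_+(\tau_2)$ at $\tau_2$. This subfamily satisfies $|U|\le1$ and (5.5) throughout $[\tau_1,\tau_2]$. A member with $\zeta=0$, if there is one, is retained.*

*Proof.* By Lemma 5.1, $\mu-\mu_0=O(\eta T)$ throughout. In the box $|U|,|V|\le1$,
$$\dot U=\Big(\beta-\frac{\dot w_+}{w_+}+O(\rho^2)\Big)U+O(T\rho^2),\qquad \dot V=-\Big(\beta+\frac{\dot w_-}{w_-}+O(\rho^2)\Big)V+O(\eta T).$$
In the variables $(U,V,\rho\vartheta,\mathfrak c/\eta)$, the Jacobian of (5.1) is
$$\operatorname{diag}\Big(\beta-\frac{\dot w_+}{w_+},\ -\beta-\frac{\dot w_-}{w_-},\ 0,\ DG\Big)+O\Big(T\rho^2+\frac{\epsilon}{\eta\rho}\Big).$$
The error is $o(1)$, and the first diagonal entry exceeds $0.34$. Hence the cone defined by (5.5) is invariant, and the $U$-component of a tangent vector in it grows at rate at least $0.3$.

Solutions can leave the box only through $|U|=1$, and $|U|$ grows exponentially where $|U|\ge\frac12$. Discard solutions as they leave. The survivors form a graph, which covers $|U|\le1$ after a bounded time.

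Inside the cone, the variational equations give the following bounds, where $\partial$ denotes the derivative along the family:
$$|\partial\dot\vartheta|=O(\rho^2)|\partial U|,\qquad \|\partial\dot{\mathfrak c}\|\le\tfrac1{10}\|\partial\mathfrak c\|+O(\epsilon/\rho)|\partial U|,$$
$$\frac d{d\tau}|\partial V|\le O(\eta T+|V|)\,|\partial U| .$$
Since $e^{-cT}$ is smaller than any power of $\epsilon$, we have $V=O(\eta T)$ on the second half of the interval. At $\tau_2$ we therefore get
$$V,\ \partial_UV=O(\eta T),\qquad \partial_U\vartheta=O(\rho^2),\qquad \partial_U\mathfrak c=O(\epsilon/\rho).$$

Finally, replace $\mu_0$ by the value of $\mu(\tau_2)$ at $U=0$. This changes $(U,V)$ by $O(\eta T)$ in $C^1$. Since $T=o(1/\rho)$, restriction to $|U|\le\frac12$ gives (5.4). ∎

A standard family of size $w$ satisfies the hypotheses of this lemma with $w_\pm(\tau_1)=w$.

## 6. An excursion with prescribed effect

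The possible excursion times will be zeros of a lacunary sum. We first show that the link phases can be chosen at these zeros.

**Lemma 6.1.** *There is an absolute constant $H$ such that the following holds for large $N$. Let*
$$f(t)=\sum_{k\in\mathbb Z}Q_k\sin(N^kt+\psi_k),$$
*where*
$$Q_0=1,\qquad C^{-1}\le N^{(1-\delta)k}Q_{-k}\le C\quad(k\ge1),\qquad \sum_{k\ge1}N^{2k}|Q_k|\le N^{-1}.$$
*Let $\Delta\in\mathbb R^d$, $d\le5$, satisfy $|\mathbf h\cdot\Delta|\ge N^2$ for all $\mathbf h\in\mathbb Z^d$ with $0<|\mathbf h|\le H$.*

*Then for every $\varphi\in\mathbb R^d$ there is a zero $t\in[0,L]$ of $f$ such that $f'\ge\frac12$ on $[t-\frac12,t+\frac12]$, and each coordinate of $t\Delta-\varphi$ is within $1$ of $2\pi\mathbb Z$. The number $L$ depends only on $N$ and an upper bound for $|\Delta|$.*

*Proof.* In this proof the $O$-constants do not depend on $N$. Choose a real trigonometric polynomial $\Pi$ on $(\mathbb R/2\pi\mathbb Z)^d$ that has mean $1$ and is nonpositive outside $[-1,1]^d$. Let $H$ bound its frequencies.

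We may take $\psi_0\in[-3\pi,-\pi]$. Since $f=\sin(t+\psi_0)+O(N^{-1/2})$ in $C^2$, it has zeros
$$t_l=2\pi l-\psi_0+v_l,\qquad v_l=O(N^{-1/2}),\qquad l\ge0,$$
and these satisfy the condition on $f'$.

Fix $\Omega=\mathbf h\cdot\Delta$ with $0<|\mathbf h|\le H$. Choose $j\ge1$ with
$$N^{1/2}\le|\Omega|N^{-(1-\delta)j}\le N^{3/2},$$
and write $Q=Q_{-j}$. Consider a progression $l=l_0+N^{j-1}y$, $y=0,\dots,N-1$. The terms of $f(2\pi l-\psi_0+v)$ with $k>-j$ do not depend on $y$. So $v_l=v(y)$ solves
$$\Gamma(v,y):=f_0(v)+\sum_{k\ge j}Q_{-k}\sin\big(N^{-k}v+2\pi N^{j-1-k}y+\psi_k'\big)=0,$$
where $f_0=\sin+O(N^{-1/2})$ in $C^2$. This equation defines $v(y)$ for all real $y$. We have
$$\Gamma_v=1+O(N^{-1/2}),\qquad \Gamma_{vv}=O(1),\qquad \Gamma_y=O(Q/N),\qquad \Gamma_{vy}=O(Q/N^2).$$
The term $k=j$ dominates $\Gamma_{yy}$. Differentiating twice therefore gives
$$v''(y)=Q(2\pi/N)^2\big(\sin(2\pi y/N+\psi_j')+O(N^{-1/2})\big).$$

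Discard the $O(N^{9/10})$ integers $y$ for which this sine has modulus below $N^{-1/10}$. At most three intervals remain. On each of them,
$$C^{-1}N^{-1/10}\Theta\le|\Omega v''|\le C\Theta,\qquad \Theta=|\Omega|N^{-(1-\delta)j-2}\in[N^{-3/2},N^{-1/2}].$$
We use van der Corput's estimate [23, Theorem 5.9]: if $0<\lambda\le|F''|\le K\lambda$ on an interval of length at most $N$, then $|\sum e^{iF(y)}|\le C(KN\lambda^{1/2}+\lambda^{-1/2})$. It bounds the sum of $e^{i\Omega t_l}$ over each interval by $O(N^{4/5})$. So the mean of $e^{i\Omega t_l}$ over the progression is $O(N^{-1/10})$.

Let $j_0$ bound all the indices $j$ that occur. For each $\mathbf h$, the set $0\le l<N^{j_0}$ is a disjoint union of such progressions. Hence the mean of $\Pi(t_l\Delta-\varphi)$ over this set is $1+O(N^{-1/10})>0$, and some $t_l$ has the required phases. ∎

**Lemma 6.2 (one cycle).** *Let a family be standard of size $\rho$ at $\tau_0$. Choose at most five links, and a sign for each. Then some subfamily is standard of size $\rho$ at a time $\tau_2\in(\tau_0,\tau_0+2T]$, and all its members satisfy the following.*

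- *We have $x\le0.6$ on $[\tau_0,\tau_2]$, and $\int_{\tau_0}^{\tau_2}|F_r|\,d\tau=O(\epsilon)$ for every link.*
- *For each chosen link, $\int_{\tau_0}^{\tau_2}F_r\,d\tau$ has the chosen sign and modulus at least $c\epsilon$.*

*Proof.* Let $h$, $\zeta^0$ and $X$ correspond to $\mu_0$, and let $b$ be given by Lemma 5.1 for one member. Parametrize the part $U>0$ of the family by the *peak time* $\sigma$, defined by
$$\xi_+(\tau_0)=\xi_+\big(\zeta^0(\tau_0-\sigma)\big).$$
It ranges over $[\sigma_0,\infty)$, where $\sigma_0=\tau_0+O(\log T)$. We consider only $\sigma=\sigma_0+O(1)$. We follow these solutions up to a time $\tau_1=\tau_0+O(\log T)$ at which $\zeta^0(\tau-\sigma)$ has returned to size $\asymp\rho$.

**Step 1: comparison with the homoclinic orbit.** On $[\tau_0,\tau_1]$, Gronwall's lemma for (5.1) loses only a factor $T^{O(1)}$. So all $\sigma$-derivatives are at most $T^{O(1)}$. The last equation of (5.1) then gives $\|\partial_\sigma\mathfrak c\|\le\epsilon T^{O(1)}$. By Lemma 5.1 and (5.4),
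$$\mu=\mu_0+b(\tau)+O(\eta\epsilon^{\delta/5}),\qquad \zeta=\zeta^0(\tau-\sigma)+O(\eta T^{O(1)}), \tag{6.1}$$
both in $C^1$ with respect to $\sigma$. In particular $x\le0.6$.

**Step 2: the splitting.** We have $\dot h=(\mu-\mu_0)x(1-x)\sin\phi+O(\epsilon)$. By (5.4), $h(\tau_0)=O(\eta\rho)$ in $C^1$. Insert (6.1) and extend the integral of $b(\tau)\dot X(\tau-\sigma)$ to $\mathbb R$. The tails cost $O(\eta\rho^2\log T)$. Integration by parts gives, in $C^1$,
$$h(\tau_1)=-\frac{\kappa_1}\kappa M(\sigma)+o(\eta),\qquad M(\sigma)=\sum_k\nu_{k,1}a_{k,1}\hat X(\nu_{k,1})\sin\big(\theta_{k,1}+\nu_{k,1}(\sigma-\tau_0)\big). \tag{6.2}$$
The coefficients are evaluated at $\tau_0$, as in Lemma 5.1.

**Step 3: the transfer.** By (4.3), (5.3), (5.4) and (6.1), on $[\tau_0,\tau_1]$ we have
$$\varphi_r(\tau)=\varphi_r^0+\Delta_r(\tau-\tau_0)+o(1).$$
Here $\varphi_r^0$ and $\Delta_r$ can be taken constant and independent of $\sigma$. Since $X$ is even,
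$$\int_{\tau_0}^{\tau_1}F_r\,d\tau=\epsilon\Big(c_r\sin\big(\varphi_r^0+\Delta_r(\sigma-\tau_0)\big)+o(1)\Big). \tag{6.3}$$
Up to real factors of modulus $\asymp1$, the coefficient $c_r$ equals $\hat X(\Delta_r)/\Delta_r$. For $r=1$, (5.3) gives the additional factor $(\mu_0-1-\Delta_1)/\mu_0$. By (4.6), $|c_r|\asymp1$ in every case.

**Step 4: the choice of $\sigma$.** We have $\nu_{k,1}=N^{k-n+\delta n}(1+o(1))$. Since $1/\delta$ is an integer, there is $k_0$ with
$$\nu:=N^{k_0-n+\delta n}\in[N^{\delta-1},1].$$
Divide $M$ by the amplitude of its $k_0$-th term, which is $\asymp\eta$, and use the variable $t=\nu(\sigma-\sigma_0-1)$.

The function $\hat X$ lies between absolute positive constants on $[0,2]$, and $\hat X(\nu')\le Ce^{-\nu'}$ for $\nu'\ge0$. The frequency with index $k_0+k$, $k\ge1$, is at least $\frac12N^{\delta+k-1}$. So by (B), the normalized amplitudes satisfy the bounds of Lemma 6.1. Replace the frequency ratios by exact powers of $N$ and add the missing low-frequency terms. This changes the normalized function by $o(1)$ in $C^1$ on bounded intervals.

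Since the leading powers of $R$ in (4.6) are different, the chosen numbers $\Delta_r/\nu$ satisfy the hypothesis of Lemma 6.1 for large $R$. We obtain $\sigma_1\in[\sigma_0+1,\sigma_0+O(1)]$ with the following properties:

- $M(\sigma_1)=o(\eta)$, and $M'\asymp\eta$ on $|\sigma-\sigma_1|\le\frac12$;
- at $\sigma_1$, each chosen phase in (6.3) is within $1$ of whichever of $\pm\pi/2$ gives the required sign.

Restrict to $|\sigma-\sigma_1|\le c'$, with $c'$ a small constant. Then (6.3) has the required sign and size.

**Step 5: the return.** Fix $\tau_1$ by $|\xi_-(\zeta^0(\tau_1-\sigma_1))|=\rho$. At that time,
$$|\xi_-|\asymp\rho,\qquad \partial_\sigma\xi_-=O(\rho),\qquad \xi_+=h/\xi_- .$$
If $c'$ is small, (6.2) shows that $|\partial_\sigma\xi_+|\asymp\eta/\rho$, and that $\xi_+$ covers an interval $[-w,w]$ with $w\asymp\eta/\rho$. Also $\partial_\sigma\vartheta=O(\log T)$ and $\|\partial_\sigma\mathfrak c\|=o(\eta)$.

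So Lemma 5.2 applies on $[\tau_1,\tau_1+T]$, with $w_+=\min(we^{(\tau-\tau_1)/10},\rho)$ and with $w_-$ a large constant multiple of $\rho$. It gives a standard family of size $\rho$ at $\tau_2=\tau_1+T$. This last interval contributes only $O(\epsilon\rho^2T)=o(\epsilon)$ to $\int|F_r|$. ∎

## 7. The inductive step

Assume $(P_n)$, and call its solution the *old solution*. The inequalities (B) hold strictly at $\tau=0$. We carry out the construction for as long as (B) holds on the members not yet discarded. Step 5 shows that (B) is strictly improved up to any such time, so by continuity it never fails.

### Step 1: planting the trigger

Give the trigger $(n,*)$ the initial value $(q,p)=\mathbf e\in\mathbb R^2$. For this mode use the unknown $\lambda_{n,*}^{1/2}e^{-i\lambda_{n,*}t/2}z_{n,*}$ in place of a logarithm. Within distance $1$ of the old solution, the first two derivatives of the vector field are bounded by $C(1+\mathcal N)$. Put
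$$K=N^{Cn}\exp(C\gamma_{n-1}W_{n-1}).$$
By (a) and Gronwall's lemma, for $|\mathbf e|\le1/K$ the solution exists on $[0,t_n]$, and its first two $\mathbf e$-derivatives are bounded by $K$.

We have $\gamma_{n-1}W_{n-1}=N^{-5\delta/4}\gamma_nW_n$, and $C$ does not depend on $N$. So for large $N$, the fixed powers of $K$ that occur below are at most $e^{\gamma W_n/100}$.

At $\mathbf e=0$, only the trigger has a nonzero first derivative. The map $\mathbf e\mapsto z_{n,*}(t_n)$ has Jacobian of modulus $1$ there, because (2.1) preserves area. Restrict $\mathbf e$ to the line that the derivative of $\zeta$ maps to the $\xi_+$-axis, and put
$$w_0=\rho e^{-\gamma W_n/10}.$$
By Taylor's formula, a segment of this line is a standard family of size $w_0$ at $\tau=0$. Indeed, the quantities $\xi_-/w_0$, $\partial_U\xi_-/w_0$, $\partial_U\vartheta$ and $\partial_U\mathfrak c$ are bounded by $K^Cw_0$. On this segment,
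$$|\mathbf e|\le e^{-\gamma_nW_n/20},\quad\text{and each unknown changes by at most }e^{-\gamma_nW_n/20}\text{ on }[0,t_n]. \tag{7.1}$$

### Step 2: waiting

Apply Lemma 5.2 repeatedly, with $w_\pm=w_0e^{\tau/10}$, up to $\tau=\gamma W_n$. We obtain a standard family of size $\rho$. During this time $\int|F_r|=O(\epsilon)$, so by (4.7) each $\log y_r$ changes by $O(\epsilon^{1/4})$.

The old solution belongs to all these families. By (5.5), for every member and throughout this step, $a_{n-1,*}$ is at most twice its value on the old solution.

### Step 3: climbing the ladder

We now apply Lemma 6.2 repeatedly. To *take $F_r>0$* or *$F_r<0$* means to choose that sign for its integral over a cycle. We always take $F_0<0$, so $\log a_\flat$ increases by at most $O(\epsilon^{1/4})$.

During one cycle each $y_r$ changes by a factor $1+o(1)$, by (4.3). For a chosen link $r$, the integral of $y_{r'}F_r$ thus has the chosen sign and modulus $\asymp\epsilon y_{r'}$. At the end of a cycle, the values of $y_r$ on different members agree up to a factor $1+o(1)$, by (5.4). We make all decisions using any one member.

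All statements below about gains and losses hold up to the cumulative error $O(\epsilon^{1/4})$ in (4.7). Terms of (4.7) containing a factor $y_{r'}\le\epsilon^5$ are $\equiv0$.

Put $\mathfrak m=N^{-1-\delta}$. There are $N-1$ rounds, each of $O(\ell_n/\epsilon)$ cycles. Since a cycle changes $\log y_r$ by $O(\epsilon)$, every round starts with all $\log y_r\ge-O(\ell_n)$.

**Round 1.** Take $F_1>0$ and $F_2<0$. Then $\log y_2$ gains at least $c\epsilon$ per cycle, and the other rungs do not grow. Stop when $y_2/2=\mathfrak m(1+o(1))$.

**Round $r$, for $2\le r<N$.** Take $F_r>0$. Take $F_{r+1}<0$ if that link exists. If $r\ge3$, also take $F_{r-1}>0$ and $F_1<0$. At most five links are prescribed. By (4.7), no rung other than $r$ and $r+1$ grows.

Consider
$$\mathcal M=\frac{y_r}r+\frac{y_{r+1}}{r+1}.$$
Let $\hat y_r,\hat y_{r+1}$ be obtained by integrating the right sides of (4.7) exactly, with the negligible terms omitted. Then $\hat y=y(1+O(\epsilon^{1/4}))$. The two contributions of $F_r$ to the derivative of $\hat y_r/r+\hat y_{r+1}/(r+1)$ cancel up to $O(\epsilon^{1/4})|F_r|$. Over $O(\ell_n/\epsilon)$ cycles they add up to $O(\epsilon^{1/4}\ell_n)=o(1)$.

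If $r\ge3$, it follows that $\mathcal M$ is constant up to $o(1)$. Moreover,
$$\frac d{d\tau}\log\frac{y_{r+1}}{y_r}\equiv r(r+1)\mathcal MF_r ,$$
so this logarithm gains at least $c\epsilon$ per cycle. After $O(\ell_n/\epsilon)$ cycles we have $y_r\le\epsilon^{10}$, and we stop.

If $r=2$, the derivative has the additional term $\hat y_2F_1$. While $y_2\ge\mathfrak m/500$, choose the sign of $F_1$ in each cycle so as to move $\mathcal M$ toward $\mathfrak m$. This keeps $\mathcal M=\mathfrak m+o(1)$. Meanwhile $\log y_3$ gains at least $c\epsilon$ per cycle. Since $y_3$ is bounded, $y_2$ drops below $\mathfrak m/500$ within $O(\ell_n/\epsilon)$ cycles.

From then on take $F_1<0$. Now $\log y_2$ loses at least $c\epsilon$ per cycle. Up to $o(1)$, $y_3$ does not decrease and $\mathcal M$ does not increase. Stop when $y_2\le\epsilon^{10}$. Then
$$0.999\,\mathfrak m-o(1)\le y_3/3\le\mathfrak m+o(1).$$

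**Outcome.** Throughout the rounds, $\sum_{r\ge2}y_r\le N^{-\delta}+o(1)$. They end at a time $\tau_e$ at which
$$|\log(a_N/\epsilon_{n+1})|\le\tfrac1{200},\qquad y_r\le2\epsilon^{10}\quad(1<r<N). \tag{7.2}$$
Their total duration is $O(\epsilon^{-9/8}T)=o(\epsilon^{1/10}\gamma W_n)$. So they end at least $1/\epsilon$ units of $\tau$ before the time $t_{n+1}$.

### Step 4: switching off the trigger

From $\tau_e$ to the end of $J$, apply Lemma 5.2 repeatedly with $w_\pm=\rho e^{-(\tau-\tau_e)/10}$. Choose any member of the final family. It satisfies
$$a_*=O\big(\epsilon\rho^2e^{-(\tau-\tau_e)/5}\big).$$
This gives the first inequality of $(P_{n+1})$(c). Also $\int|F_r|=O(\epsilon)$ in this step, so (7.2) persists up to factors $1+o(1)$.

### Step 5: closing the estimates

By Lemma 4.1(i) and Step 3, throughout the stage
$$|a_1+a_*-a_1(t_n)|\le(N^{-\delta}+o(1))\epsilon .$$
Take $N^{-\delta}\le1/200$. Together with Lemma 4.1(ii), the bound on $a_\flat$, and (7.2), this proves $(P_{n+1})$(b).

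We have $\mathcal N\le2\gamma_n$ during Step 2. On the rest of $[t_n,t_{n+1}]$, which has length $o(W_n)$, we have $\mathcal N=O(\gamma_n)$. With (7.1) and Lemma 4.1(i), this proves $(P_{n+1})$(a).

It remains to bound the earlier triggers.

- *The trigger $(n-1,*)$.* By Step 2, $\log a_{n-1,*}\le-\gamma_{n-1}W_n/6$ at time $t_n+W_n$. By (4.5), it then grows by at most $(CN^{-1/2}+o(1))\gamma_{n-1}W_n$ on the rest of $J$. So it stays below $-0.16\,\gamma_{n-1}W_n$.

- *A non-frozen trigger $(k,*)$ with $k\le n-2$.* By (4.5), $\log a_{k,*}$ grows on $J$ by at most $C\gamma_kW_n+O(\epsilon^{-0.29})$. We have $W_n\le N^{-(n-k-1)/2}W_{k+1}$. Since the mode is not frozen, we also have $\gamma_kW_{k+1}\ge c\epsilon^{-1.2}$ and $2^{k-n}\ge c\epsilon^{1/2}$. So the growth is at most $\frac1{20}2^{k-n}\gamma_kW_{k+1}$.

- *A frozen trigger.* The growth is $O(\epsilon^{1/4})\le2^{-n}$, which satisfies the same bound.

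This proves the rest of $(P_{n+1})$(c).

The same estimates hold at intermediate times. They give $s-s(t_n)=O(\bar\epsilon)$ and $a_*\le0.62\,\epsilon$. They put the carrier ratios in (B) in $[0.97,1.03]$, and give $\sum_{r\ge2}a_r\le(1+o(1))\epsilon_{n+1}$.

For the last sum in (B), the frozen modes other than the background have $\nu_j=O(\epsilon^3)$ and total energy $o(1)$. The background contributes $O(1/\gamma)$, and the other invisible modes contribute $O(\epsilon^5)$. So this sum is $o(\epsilon^3)$, and (B) is strictly improved.

All inequalities in $(P_{n+1})$ now hold with a margin that is uniform over the modes. Finally, thicken the finitely many modes that become frozen at stage $n+1$. Choose their intervals so small that these inequalities persist and that no unknown changes by more than $\epsilon_n/2$. This proves $(P_{n+1})$. ∎

## 8. End of the proofs

**Proof of Theorem 1.** On $[0,t_n]$, the solutions given by $(P_n)$ and $(P_{n+1})$ differ by at most $\epsilon_n$ in $s$ and in the logarithms of the modes already present. On that interval the new trigger contributes at most $\epsilon_n$ to $\mathcal N$.

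Hence the solutions converge to a solution of (2.2) on $[0,t_\infty)$. In the limit all modes are thick, $\mathcal N$ is locally bounded, $s=s_*+o(1)$, and
$$a_{n,1}(t_n)\ge\epsilon_n/2\qquad(n\ge n_0).$$
Formula (2.4) gives a solution of (K) up to the finite physical time $T_*=\int_0^{t_\infty}g(s)\,dt$.

By the choice of data and (7.1), the rungs and the trigger of generation $k$ have
$$a_j(0)\le Ce^{-\ell_k},\qquad \ell_k=(N^k)^{\delta/8}.$$
Since $|(\log a_j)'|\le C\mathcal N$ for all $j$, the same decay holds uniformly on compact subintervals of $[0,t_\infty)$. Thus $u$ and $u_t$ are continuous with values in $D(e^{A^{\beta_0}})$, for $\beta_0=\delta/20$.

At the physical time corresponding to $t_n$,
$$\|(u,u_t)\|_{\mathcal H^{1+\alpha}}^2\ge c\,N^{2\alpha n}\epsilon_n=c\,N^{(2\alpha-\delta)n}\longrightarrow\infty .\qquad∎$$

**Proof of Theorem 3.** For $m=1+s$ we have $s_*=0$, so there is no background mode. The initial displacement is carried by the triggers alone. The scaling
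$$u\mapsto L^{(d-2)/2}u(Lt,Lx)$$
preserves the equation and the $L^2$ norms of $\nabla u$ and $u_t$, and it multiplies frequencies by $L$.

Take $L=N^{-n_0}$. The initial carriers then have frequencies at most $2$, and the triggers have frequencies at least $1/2$. The squared $H^k\times H^{k-1}$ norm of the rescaled data is therefore at most a constant times
$$\sum_{j\ge n_0/2}\epsilon_j+\sum_{j\ge n_0}N^{2k(j+1)}e^{-\ell_j}.$$
This tends to $0$ as $n_0\to\infty$. ∎

## References

1. A. Arosio, S. Garavaldi, *On the mildly degenerate Kirchhoff string*, Math. Methods Appl. Sci. 14 (1991), 177–195.
2. A. Arosio, S. Panizzi, *On the well-posedness of the Kirchhoff string*, Trans. Amer. Math. Soc. 348 (1996), 305–330.
3. V. I. Arnold, *Instability of dynamical systems with many degrees of freedom*, Dokl. Akad. Nauk SSSR 156 (1964), 9–12.
4. P. Baldi, E. Haus, *On the existence time for the Kirchhoff equation with periodic boundary conditions*, arXiv:1805.01189.
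5. P. Baldi, E. Haus, *On the normal form of the Kirchhoff equation*, arXiv:2006.01136.
6. S. Bernstein, *Sur une classe d'équations fonctionnelles aux dérivées partielles*, Izv. Akad. Nauk SSSR Ser. Mat. 4 (1940), 17–26.
7. L. Campos, R. Killip, M. Vişan, *Existence and equicontinuity of solutions to the Kirchhoff–Pohozaev wave equation*, arXiv:2608.25047.
8. T. Cazenave, F. B. Weissler, *Unstable simple modes of the nonlinear string*, Quart. Appl. Math. 54 (1996), 287–305.
9. P. D'Ancona, S. Spagnolo, *A class of nonlinear hyperbolic problems with global solutions*, Arch. Rational Mech. Anal. 124 (1993), 201–219.
10. V. Gelfreich, D. Turaev, *Unbounded energy growth in Hamiltonian systems with a slowly varying parameter*, Comm. Math. Phys. 283 (2008), 769–794.
11. M. Ghisi, M. Gobbino, *A road map to the blow-up for a Kirchhoff equation with external force*, Nonlinearity 37 (2024), 015012.
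12. M. Ghisi, M. Gobbino, *Billiards, refraction, and blow-up for Kirchhoff equations*, arXiv:2609.14502.
13. J. M. Greenberg, S. C. Hu, *The initial-value problem for a stretched string*, Quart. Appl. Math. 38 (1980), 289–311.
14. E. Haus, S. Marrocco, *Quasilinear normal form for the Kirchhoff–Pohožaev equation*, arXiv:2607.29226.
15. R. Manfrin, *On the global solvability of Kirchhoff equation for non-analytic initial data*, J. Differential Equations 211 (2005), 38–60.
16. T. Matsuyama, L. Neyt, *The global solvability of the Kirchhoff equation with Sobolev data*, arXiv:2207.02076.
17. T. Matsuyama, M. Ruzhansky, *Asymptotic integration and dispersion for hyperbolic equations*, arXiv:0709.1678.
18. T. Matsuyama, M. Ruzhansky, *Global well-posedness of Kirchhoff systems*, arXiv:1211.3009.
19. T. Matsuyama, M. Ruzhansky, *Global solvability of the Kirchhoff equation with Gevrey data*, Chuo Math preprint 112 (2015).
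20. K. Nishihara, *On a global solution of some quasilinear hyperbolic equation*, Tokyo J. Math. 7 (1984), 437–459.
21. S. I. Pohozaev, *On a class of quasilinear hyperbolic equations*, Math. USSR Sb. 25 (1975), 145–158.
22. S. I. Pohozaev, *A quasilinear hyperbolic Kirchhoff equation*, Differentsial'nye Uravneniya 21 (1985), 101–108.
23. E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed., Oxford University Press, 1986.
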